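# Scaling relations for the Burgers equation with Poisson forcing in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inviscid Burgers equation in $\mathbb R^d$ driven by a homogeneous Poisson point field. For every $d$ and all large times $t$, we show that the standard deviation of the optimal action, its nonrandom fluctuation, and the squared transversal displacement of the minimizer divided by $t$ agree up to factors $t^{o(1)}$. The same quantity controls the spatial increments of solutions, uniformly in time. This proves the KPZ relations $\chi=2\xi-1$ and $\alpha+z=2$ for this model with no unproved hypothesis. We also bound the density of long minimizers and deduce that there are no global minimizers whenever $\chi>0$.

## 1. Introduction

The inviscid Burgers equation
$$\partial_tu+(u\cdot\nabla)u=-\nabla F,\qquad x\in\mathbb R^d,$$
describes a pressureless flow under a potential force. Its entropy solutions of gradient type $u=\nabla U$ are given by the Lax–Oleinik formula
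$$U(t,x)=\inf_{\gamma(t)=x}\Big\{U(0,\gamma(0))+\int_0^t\Big(\tfrac12|\dot\gamma(s)|^2-F(s,\gamma(s))\Big)ds\Big\}.\tag{1.1}$$
When $F$ is random, this is a problem about optimal paths in a random medium.

The ergodic theory on the circle was developed in [13]. Bakhtin [5] introduced forcing concentrated at Poisson points and treated spatially localized forcing on the line. Bakhtin, Cator and Khanin [6] then constructed stationary solutions for the homogeneous field with $d=1$. The question left open by this program is the size of the fluctuations; see the introduction of [6] and the survey [7].

Over a time $t$, the optimal action is expected to fluctuate by $t^\chi$ and the optimal path to wander by $t^\xi$. Increments of $U$ over a distance $r$ should have size $r^\alpha$ and relax in time $r^z$. For $d\ge2$ no exact values of these exponents are known. The main exact predictions [15, 17] are the relations
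$$\chi=2\xi-1,\qquad \alpha+z=2.$$

Inequalities between different versions of $\chi$ and $\xi$ go back to [16, 18, 21]. Chatterjee [11] and Auffinger and Damron [3] proved the first relation for first-passage percolation, assuming that the exponents exist in a strong sense. That assumption includes concentration at the scale of the standard deviation, which is also a hypothesis in [2]. The nonrandom fluctuation is compared with the random one, again conditionally, in [4]. Basu, Sidoravicius and Sly [9] obtained unconditional results, sharp up to constants, for rotationally invariant models in the plane. Their proof depends on planarity.

The closest work in higher dimensions is that of Dembin, Elboim, Hadas and Peled [12] on minimal surfaces in shift-invariant environments, which include directed paths. They bound the displacement by the energy fluctuation, and they bound the effect of resampling the bulk of the environment by the displacement. For paths they also estimate the standard deviation from both sides through the displacements at all dyadic distances from the endpoints. This leaves open the possibility that most of the fluctuation is produced near the endpoints and is not reflected in the wandering at the top scale.

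In this paper we exclude that possibility for the Poisson model, and prove both relations in every dimension and at every large scale. The main step is to find a time scale on which every minimizer must bend. Straightening a single bend by a shear preserves the law of the forcing, and it changes the action by nearly the full fluctuation scale.

Section 2 describes the model and Section 3 states the results. Section 4 proves uniform bounds on the action in terms of one auxiliary function, whose growth is studied in Section 5. Section 6 contains the bending argument. The scaling relations are proved in Section 7 for the action and in Section 8 for solutions. Section 9 treats global minimizers.

## 2. Poissonian forcing and shears

Let $\omega$ be a Poisson field in $\mathbb R\times\mathbb R^d$ with Lebesgue intensity, defined on a complete probability space. Almost surely its points have distinct times. For an absolutely continuous path $\gamma:[s,t]\to\mathbb R^d$, set $K(\gamma)=\frac12\int|\dot\gamma|^2$. Let $N(\gamma)$ be the number of points of $\omega$ that $\gamma$ *collects*, that is, visits during $[s,t)$. As in [5], $N$ replaces the integral of $F$ in (1.1), so the action is $K-N$.

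Let $A(P,Q)$ be the infimum of the action over paths from $P$ to $Q$. A *minimizer* is a path that realizes this infimum for its own endpoints. The *chord* of a path is the segment joining its endpoints. Distances between paths are measured at equal times.

**Lemma 2.1.** *Let $M_t$ be the supremum of $2N-K$ over paths on $[0,t]$ with $\gamma(0)=0$. Then $\mathsf Ee^{M_t}\le2e^{\beta t}$ for some constant $\beta$, and $\mathsf EM_t=o(t)$ as $t\to0$.*

*Proof.* Among paths through $j$ given points, $K$ is smallest on the broken line through them that is constant after the last one. By the Mecke formula, the expected sum of $e^{2j-K}$ over these broken lines is
$$e^{2j}\int_{r_1+\dots+r_j\le t}\prod_i(2\pi r_i)^{d/2}\,dr_i.$$
Inserting the factor $e^{\beta(t-\sum r_i)}\geq 1$ bounds this by $2^{-j}e^{\beta t}$ for large $\beta$. It is also at most $(Ct^{1+d/2})^j$. Sum the first bound over $j\ge0$. Summing the second over $j\ge1$ bounds $\mathsf E(e^{M_t}-1)$. ∎

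A path from the origin with nonpositive action satisfies $K\le N\le M_t$, and hence
$$\max|\gamma|\le\sqrt{2tM_t}.\tag{2.1}$$
For continuous piecewise linear $\varphi$, the *shear* $(r,x)\mapsto(r,x+\varphi(r))$ preserves the law of $\omega$. By (2.1) and affine shears, minimizers exist and are broken lines.

Distinct broken lines with the same endpoints and with vertices in $\omega$ have a.s. distinct actions, since the difference of their kinetic terms is a nonconstant polynomial in the positions of the vertices. So the minimizer is a.s. unique for given endpoints, and simultaneously for all pairs of endpoints in $\omega$. The same holds when one end is free.

Write $A_t=A((0,0),(t,0))\le0$. By subadditivity and Lemma 2.1,
$$\mu=-\lim_{t\to\infty}\mathsf EA_t/t=\sup_t(-\mathsf EA_t/t)\in(0,\infty).$$
For $P=(s,x)$ and $Q=(t,y)$, define the *excess*
$$X(P,Q)=\frac{|y-x|^2}{2(t-s)}-A(P,Q)-\mu(t-s)\ \ge\ -\mu(t-s).$$
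It is invariant under affine shears, so it has the law of $X_{t-s}$, where $X_t=-A_t-\mu t$.

For a path of duration $\tau$ and a velocity $v$, put
$$Y_v(\gamma)=N(\gamma)-\tfrac12\int|\dot\gamma-v|^2-\mu\tau .$$
This is additive under concatenation. If $D$ is the displacement of $\gamma$ minus $v\tau$, then
$$Y_{v+w}(\gamma)=Y_v(\gamma)+w\cdot D-\tfrac12|w|^2\tau,\qquad \sup_{\gamma:P\to Q}Y_v(\gamma)=X(P,Q)-\frac{|D|^2}{2\tau}.\tag{2.2}$$
Taking $v$ to be the velocity of the chord gives two consequences. First, $X$ is superadditive along straight lines. Second, if a minimizer from $P_0$ to $P_k$ passes through $P_1,\dots,P_{k-1}$, then
$$X(P_0,P_k)\le\sum_jX(P_{j-1},P_j).\tag{2.3}$$

Finally, let
$$f(t)=-\mathsf EX_t,\qquad \sigma(t)=\sup_{s\le t}\mathsf EX_s^-,$$
where $X^-$ is the negative part. Then $0\le f(t)\le\sigma(t)\le\mu t$, and Lemma 2.1 shows that $f(t)>0$ for small $t$. Superadditivity gives $\sigma(kt)\le\lceil k\rceil\sigma(t)$, and the same inequality for $f^*(t)=\sup_{s\le t}f(s)$.

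## 3. Main results

Let $\gamma_t$ be the minimizer from $(0,0)$ to $(t,0)$. Set
$$\operatorname{sd}(t)=\sqrt{\operatorname{Var}A_t},\qquad \ell(t)=\mathsf E\max|\gamma_t|.$$
Note that $f(t)=\mathsf EA_t+\mu t$ is the nonrandom fluctuation. We write $g(t)\approx h(t)$ if $g(t)/h(t)=t^{o(1)}$ as $t\to\infty$.

**Theorem 3.1.** *For every $d\ge1$ and $p\ge1$,*
$$\frac{\ell(t)^2}{t}\approx\operatorname{sd}(t)\approx f(t)\approx\|A_t-\mathsf EA_t\|_p .$$
*Moreover, for all $\varepsilon,m>0$,*
$$\mathsf P\big\{|A_t+\mu t|>t^\varepsilon\operatorname{sd}(t)\ \text{ or }\ \max|\gamma_t|>t^\varepsilon\ell(t)\big\}=O(t^{-m}).$$

**Theorem 3.2.** *Let $U$ be the solution with zero initial condition, and let $\Gamma_t$ be the optimal path in (1.1) for $U(t,0)$. Let $x=x(\tau)$ satisfy $|x|\approx\ell(\tau)$. Then, as $\tau\to\infty$, uniformly in $t\ge\tau$,*
$$\mathsf E|U(t,x)-U(t,0)|\approx\operatorname{sd}(\tau),\qquad \mathsf E\max_{t-\tau\le r\le t}|\Gamma_t(r)|\approx\ell(\tau).$$
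*Also, $\sqrt{\operatorname{Var}U(t,0)}\approx\operatorname{sd}(t)$.*

Let $\chi^\pm$ be the upper and lower limits of $\log\operatorname{sd}(t)/\log t$, and define $\xi^\pm$ from $\ell(t)$ in the same way. The following is immediate from the two theorems.

**Corollary 3.3.** *In every dimension, $\chi^+=2\xi^+-1$ and $\chi^-=2\xi^--1$. In particular, $\chi$ exists as a limit if and only if $\xi$ does. In that case, with $z=1/\xi$ and $\alpha=\chi/\xi$,*
$$\mathsf E|U(t,x)-U(t,0)|=|x|^{\alpha+o(1)}\quad\text{uniformly in }t\ge|x|^z,\qquad\text{and}\qquad \alpha+z=2.$$

A *global minimizer* is a path on $\mathbb R$ all of whose finite restrictions are minimizers. For localized forcing one exists [5]. Let $p_R(T)$ be the probability that some minimizer on $[-T,T]$ satisfies $\gamma(0)\in[0,1)^d$ and $\max|\gamma-\gamma(0)|\le RT$.

**Theorem 3.4.** *For every $R\ge1$,*
$$\liminf_{T\to\infty}\frac{\log p_R(T)}{\log T}\le-d\chi^+.$$
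*If $\chi^+>0$, then a.s. there is no global minimizer. If $d=1$, then $\chi^-\ge1/5$.*

**Remark 3.5.** We do not prove that the exponents exist as limits, nor that $\chi^+>0$ for $d\ge2$. Theorems 3.1 and 3.2 need neither fact. The nonexistence statement in Theorem 3.4 is therefore unconditional here only for $d=1$. Also, our comparisons lose factors $t^{o(1)}$, while the planar results of [9] lose only constants.

## 4. Uniform bounds on the action

Constants $C,c$ may depend on $d$ and on the fixed exponents $\varepsilon,\eta,p$. Events indexed by $n$ hold *with overwhelming probability* (w.o.p.) if, for every $m$, they fail with probability $O(n^{-m})$, uniformly in all other parameters. Polynomially many such events hold simultaneously w.o.p. By Lemma 2.1, the variables considered below have polynomially bounded moments, so the exceptional events contribute $o(1)$ to their moments.

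We use the BK inequality for Poisson fields [10]: if $E$ is an increasing event in a bounded region, then the probability that $\omega$ contains $m$ disjoint subconfigurations belonging to $E$ is at most $\mathsf P(E)^m$.

Let $B_n=[-n^3,n^3]^{d+1}$.

**Proposition 4.1.** *Let $\varepsilon\in(0,1)$, $1\le s\le n$ and $\Theta=n^\varepsilon\sigma(s)$. The following hold w.o.p.*

*(a) $X(P,Q)\ge-\Theta$ for all $P,Q\in B_n$ with time difference in $(0,s]$.*

*(b) $Y_v(\gamma)\le\Theta$ for all $|v|\le n^4$ and all paths in $B_n$ of duration at most $s$.*

*Proof of (a).* Let $g(t)=\sup_{r\le t}\|X_r^-\|_p$. The variable $X_r^-$ is at most a sum of $k$ independent copies of $X_{r/k}^-$. Rosenthal's inequality for nonnegative summands gives
$$g(t)\le C_pk\,\sigma(t)+C_pk^{1/p}g(t/k).$$
Fix $k$ with $k^{1/p}\ge C_p$, and iterate until the argument is below 1, where $g\le\mu$. This yields $g(t)\le Ct^{2/p}\sigma(t)$ for $t\ge1$.

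Since $p$ is arbitrary, Markov's inequality shows that w.o.p. $X(P',Q')\ge-\Theta/2$ for all lattice points $P',Q'\in2B_n$ with time difference at most $s$.

Now take general $P,Q$. If their time difference is at most 5, then $X(P,Q)\ge-5\mu$. Otherwise choose lattice points $P',Q'$ within $\sqrt d$ of the segment $PQ$, between one and two time units inside its ends. Join $P$ to $P'$ and $Q'$ to $Q$ by straight segments. By (2.2), $X(P,Q)\ge X(P',Q')-C$.

*Proof of (b).* Put
$$\lambda=n^{\varepsilon/2}\sigma(s),\quad L=\lceil\log^2n\rceil,\quad \Lambda=2L\lambda+1,\quad R=\sqrt{2s\Lambda}.$$
Let $E$ be the event that some path in the cylinder $Z=[0,2s]\times\{|x|\le3R\}$ has $Y_0\ge\lambda$.

We first bound $\mathsf P(E)$. Let $h=sL^3$. On $E$, connect such a path optimally to $(-h,0)$ and to $(2s+h,0)$. Apply (a) with parameters $(n^2,2h,\varepsilon/8)$ in place of $(n,s,\varepsilon)$. Together with (2.2), it shows that w.o.p. the two connections cost at most
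$$2n^{\varepsilon/4}\sigma(2h)+9R^2/h=o(\lambda).$$
So the excess between these two fixed points is at least $\lambda/2$. Since $\mathsf EX_r^+\le\mathsf EX_r^-$, we get $\mathsf P(E)\le2\sigma(3h)/\lambda+o(1)\le1/2$ for large $n$.

Along a path, $Y_0$ increases by jumps of size at most 1. Thus a path in $Z$ with $Y_0\ge2L\lambda$ splits into $L$ consecutive pieces with $Y_0\ge\lambda$. By the BK inequality, such a path exists with probability at most $2^{-L}$.

Apply this to the translated and sheared cylinders whose axes start at lattice points and have velocities in $n^{-3}\mathbb Z^d$, within polynomial ranges. Rounding a velocity changes $Y$ by at most 1 on these cylinders. So w.o.p. the following holds:

$(\ast)$ If $|v|\le2n^4$ and a path in $B_n$ of duration at most $s$ stays within $2R$ of a line of velocity $v$, then $Y_v\le\Lambda$.

Finally, take any path and velocity as in (b). Cut the path each time $\gamma(r)-vr$ has moved by distance $R$ since the previous cut. For a completed piece with relative displacement $D$, put $w=D/s$. The piece stays within $2R$ of a line of velocity $v+w$, so $(\ast)$ and (2.2) give
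$$\Lambda\ge Y_{v+w}\ge Y_v+R^2/(2s)=Y_v+\Lambda.$$
Each completed piece therefore has $Y_v\le0$, and the last piece has $Y_v\le\Lambda$. The total is at most $\Lambda\le\Theta$. ∎

**Lemma 4.2.** *Suppose (a) and (b) hold and $n$ is large. Let $\gamma$ be a minimizer in $B_n$ on an interval $[a,a']$ of length in $[1,s]$. Its deviation $D$ from its chord at time $r$ satisfies $|D|^2\le6\Theta\max(r-a,1)$.*

*Proof.* Let $v$ be the velocity of the chord, and let $\tau=\max(r-a,1)$. By (b) with velocity $v+D/\tau$ and by (2.2), the part of $\gamma$ before time $r$ has $Y_v\le\Theta-|D|^2/(2\tau)$. The remaining part has $Y_v\le\Theta$. By (a), their sum is at least $-\Theta$. ∎

Take $n=s=t$. By (2.1), $\gamma_t$ lies in $B_t$ w.o.p. Hence, w.o.p.,
$$|X_t|\le t^\varepsilon\sigma(t),\qquad \max|\gamma_t|^2\le6t^{1+\varepsilon}\sigma(t).\tag{4.1}$$
In particular, for $t\ge1$,
$$\sup_{r\le t}\|X_r\|_p\le Ct^\varepsilon\sigma(t),\qquad \ell(t)^2\le Ct^{1+\varepsilon}\sigma(t).\tag{4.2}$$

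## 5. Growth of the fluctuation scale

**Lemma 5.1.** *For every $\varepsilon>0$ and $1\le s\le t$, $\ \sigma(t)\le Ct^\varepsilon(t/s)^{1/2}\sigma(s)$.*

*Proof.* We may assume $\varepsilon<1/4$. Write $H(t)=t^\varepsilon(t/s)^{1/2}\sigma(s)$. Divide $[0,t]$ into $\lceil t/s\rceil$ equal slabs, and let $\omega^j$ be $\omega$ with slab $j$ resampled. If $\gamma_t$ enters and leaves that slab at $P$ and $Q$, then w.o.p.
$$X_t(\omega)-X_t(\omega^j)\le X^\omega(P,Q)-X^{\omega^j}(P,Q)\le2t^{\varepsilon/2}\sigma(s),$$
by Proposition 4.1. The same bound holds with the two configurations exchanged. Burkholder's inequality for the Doob martingale gives
$$\|X_t-\mathsf EX_t\|_p\le Ct^{-\varepsilon/2}H(t).\tag{5.1}$$

To bound $f$ we use a standard doubling argument (cf. [1, 14]). Let $t\ge\max(s,3)$. Cut $\gamma_{2t-2}$ at its midpoint, and extend each half for one time unit to the nearest lattice site $y$. Then w.o.p.
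$$X_{2t-2}\le C+\max_{y\in\mathbb Z^d,\,|y|\le t^3}\big[X((0,0),(t,y))+X((t-2,y),(2t-2,0))\big].$$
Each term in the bracket has the law of $X_t$. Applying (5.1) with $3d/p\le\varepsilon/2$ and taking expectations gives
$$f(t)\le\tfrac12f(2t-2)+CH(t).$$
Iterate along $t_j=2+2^j(t-2)$. Since $2^{-j}f(t_j)\to0$, we get $f(t)\le C\sum_j2^{-j}H(t_j)\le CH(t)$. With (5.1), this proves the lemma. ∎

**Lemma 5.2.** *For every $\varepsilon>0$ and $t\ge1$, $\ \sigma(t)\le Ct^\varepsilon f^*(t)$.*

*Proof.* Let $t$ be large and $1\le s\le t$. Take $x$ with $|x|^2=54st^\varepsilon\sigma(t)$. Let $X'$ and $X''$ be the excesses from $(0,0)$ to $(s,0)$ and from $(0,x)$ to $(s,x)$.

By Lemma 4.2, the two minimizers stay w.o.p. in disjoint cylinders of radius $|x|/3$. So $X'$ and $X''$ coincide w.o.p. with independent, identically distributed variables. By Jensen's inequality,
$$\mathsf E|X'-X''|\ge\mathsf E|X_s-\mathsf EX_s|-o(1).$$

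Let $h=st^{2\varepsilon}$. Choose the better of the two paths and connect it optimally to $(-h,0)$ and $(s+h,0)$. The choice is independent of the two outer slabs, so
$$0\ge\mathsf EX_{s+2h}\ge-2f(h)-f(s)+\tfrac12\mathsf E|X'-X''|-|x|^2/h .$$
It follows that
$$\mathsf EX_s^-\le Cf^*(t^{1+2\varepsilon})+Ct^{-\varepsilon}\sigma(t)+o(1)\le Ct^{2\varepsilon}f^*(t)+\tfrac12\sigma(t).$$
For $s<1$ we have $\mathsf EX_s^-\le\mu\le Cf^*(t)$. Take the supremum over $s$ and rename $\varepsilon$. ∎

## 6. Bending of minimizers

Throughout this section we fix $\eta\in(0,1/2)$ and set $\varepsilon=\eta/100$ and $k=\lceil t^{8\varepsilon}\rceil$.

**Proposition 6.1.** *For all large $t$ there are $b\in(0,\mu t]$ and $T\in[1,t^{1-\eta/2}]$ such that*
$$\sigma(t)\le bt^{3\eta},\qquad (T/t)\,\sigma(t)\le bt^{-\eta/3},\tag{6.1}$$
*and the following holds for each deterministic interval $I=[a,a+T]\subset[0,t]$. With overwhelming probability, every minimizer on $I$ contained in $B_t$ deviates from its chord by at least $c\sqrt{Tb/k}$ at one of the times $a+jT/k$, $0<j<k$.*

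*Proof.* **Choice of scale.** Choose $s\le t^{1-\eta}$ at which $f(s)s^{-\eta}$ is at least half its supremum over $(0,t^{1-\eta}]$. (A similar choice of record scales is made in [9].) Put $b=f(s)$ and $\bar s=\max(s,1)$. Since $f(r)\le\mu r$ and $f$ is positive near 0, both $s$ and $b$ are bounded below by a positive constant. By construction,
$$f(r)\le2b(r/s)^\eta\qquad(r\le t^{1-\eta}).\tag{6.2}$$
Hence $f^*(\bar s)\le Cb$. Lemmas 5.2 and 5.1 and (4.2) give
$$\sup_{r\le\bar s}\|X_r\|_p\le Cbt^{2\varepsilon},\qquad \sigma(r)\le Cbt^{2\varepsilon}(r/\bar s)^{1/2}\quad(\bar s\le r\le t).\tag{6.3}$$

Let
$$h=32^{-1/\eta}s,\qquad s'=s-2h,\qquad \rho^2=hb/8,\qquad T=ks'.$$
Then $s'\geq 2h$ and $\bar s\le T\le t^{1-\eta/2}$. By (6.2) and Lemma 5.2,
$$\sigma(t)\le2t^\eta\sigma(t^{1-\eta})\le Cbt^{2\eta+\varepsilon}.$$
By (6.3), $(T/t)\sigma(t)\le Ckbt^{2\varepsilon}(s/t)^{1/2}\le Cbt^{10\varepsilon-\eta/2}$. This proves (6.1).

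**One step of a narrow column.** Let
$$S=\max\{X((0,x),(s',y)):|x|,|y|\le\rho\}.$$
Choose a maximizing pair $(x,y)$ as a function of the slab $[0,s')$, and connect it optimally to $(-h,0)$ and $(s'+h,0)$. The excesses $X^{(1)},X^{(2)}$ of the two connections have the law of $X_h$, by independence of slabs. The kinetic corrections in (2.2) total at most $2\rho^2/h=b/4$. Therefore
$$X((-h,0),(s'+h,0))\ge X^{(1)}+S+X^{(2)}-b/4 .$$
The left side has mean $-b$, and $f(h)\le b/16$ by (6.2). Together with $S\ge X_{s'}$ and (6.3), this gives
$$\mathsf ES\le-b/2,\qquad \|S\|_p\le Cbt^{2\varepsilon}.$$

**A column of $k$ steps.** Fix a line. Let $S_j$ be the largest excess between points within $\rho$ of the line at times $a+(j-1)s'$ and $a+js'$. The variables $S_1,\dots,S_k$ are independent copies of $S$. Hence, for every $p\ge2$,
$$\mathsf P\Big\{\sum_jS_j>-kb/4\Big\}\le C\big(t^{2\varepsilon}/\sqrt k\big)^p\le Ct^{-2\varepsilon p}.$$
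So w.o.p. $\sum_jS_j\le-kb/4$ simultaneously for a polynomial family of lines that approximates every chord in $B_t$ over $I$ within $\rho/2$.

Suppose a minimizer on $I$ in $B_t$ is within $\rho/2$ of its chord at all the times $a+js'$. By (2.3), its excess is at most $-kb/4$. But by Proposition 4.1(a) and (6.3), w.o.p. its excess is at least
$$-t^\varepsilon\sigma(T)\ge-Cbt^{3\varepsilon}\sqrt k .$$
These bounds are incompatible for large $t$, because $\sqrt k\ge t^{4\varepsilon}$. It remains to note that $\rho/2\ge c\sqrt{Tb/k}$. ∎

With $c$ from Proposition 6.1, set
$$\delta=\frac{2c^2b}{dk},\qquad q=\frac1{50dk}.$$
For large $t$, (6.1) gives
$$q^2\delta\ge\sigma(t)t^{-4\eta},\qquad t^\varepsilon(T/t)\sigma(t)=o(q\delta).\tag{6.4}$$

In the next statement, $V$ is the maximum of $Y_0$ over paths on $[0,t']$, $t'\ge t$, with a given starting point and a given or free end. Its maximizer is $\gamma$. Also, $V'$ is the maximum of $N-K'$ over a deterministic class of paths, for some deterministic functional $K'$, and it is attained at $\gamma'$. The subscript 1 denotes the first coordinate.

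**Proposition 6.2.** *Let $t$ be large, $I$ as in Proposition 6.1, and $m\in\mathbb R$. Suppose that, with probability at least $1-q$, the path $\gamma|_I$ lies in $B_t$ and $\gamma_1<m<\gamma_1'$ throughout $I$. Then*
$$\mathsf P\{|V-V'|\ge\delta/4\}>q .$$

*Proof.* Let $y=c\sqrt{Tb/(dk)}$. By Proposition 6.1 and the pigeonhole principle, there are a deterministic time $r$ inside $I$ and a signed coordinate vector $e$ with the following property. With probability at least $1/(4dk)$, the deviation $D$ of $\gamma|_I$ from its chord at time $r$ satisfies $e\cdot D\ge y$.

Let $\varphi$ vanish outside $I$, equal $-ye$ at time $r$, and be linear on the two parts of $I$. Put $\kappa=(r-a)^{-1}+(a+T-r)^{-1}\ge4/T$. On the event above,
$$K(\gamma+\varphi)-K(\gamma)=-\kappa y\,(e\cdot D)+\tfrac12\kappa y^2\le-2y^2/T=-\delta .$$
Let $\omega^\varphi$ be the sheared configuration. The path $\gamma+\varphi$ is admissible and collects the images of the points of $\gamma$. Thus $V(\omega^\varphi)\ge V(\omega)+\delta$ on that event.

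Let $\omega'$ be $\omega$ with the slab over $I$ resampled independently. The pairs $(\omega,\omega')$ and $(\omega^\varphi,\omega')$ have the same law. Therefore
$$\mathsf P\{|V(\omega)-V(\omega')|\ge\delta/2\}\ge\frac1{8dk}>6q.\tag{6.5}$$

Let $\omega''$ agree with $\omega'$ on the part $\{x_1<m\}$ of the slab, and with $\omega$ elsewhere. With probability at least $1-3q$, the separation hypothesis holds for all three of $\omega,\omega',\omega''$.

On that event, the maximizers for $V$ in $\omega'$ and $\omega''$ avoid the region where these two configurations differ. So $V(\omega')=V(\omega'')$. Likewise $V'(\omega'')=V'(\omega)$. Hence
$$V(\omega')-V(\omega)=(V-V')(\omega'')-(V-V')(\omega).$$
By (6.5), $6q<3q+2\mathsf P\{|V-V'|\ge\delta/4\}$. ∎

## 7. The scaling relation for the action

We keep the notation of Section 6. The comparison of two tubes in the next lemma follows the idea of [12, 16]. The new input is Proposition 6.2.

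**Lemma 7.1.** *Let $\gamma$ maximize $Y_0$ on $[0,t']$ with $\gamma(0)=0$, where either $t'=t$ and $\gamma(t)=0$, or $t'\ge t$ and the end is free. For large $t$,*
$$\Big(\mathsf E\max_{r\le t}|\gamma(r)|\Big)^2\ge c\,t^{1-4\eta}\sigma(t).$$

*Proof.* Let $w^2=\delta t/500$, and suppose that $\mathsf P\{\max_{r\le t}|\gamma(r)|>w\}\le q/2$.

Let $\psi$ vanish outside $[0,t]$, equal $6we_1$ at time $t/2$, and be linear on the two halves. Let $V'$ be the maximum of $Y_0(\gamma')+K(\gamma')-K(\gamma'-\psi)$ over the same class of paths. By shear invariance, $\gamma'-\psi$ has the law of $\gamma$. So, with probability at least $1-q$, both $\gamma$ and $\gamma'-\psi$ stay within $w$ of the axis during $[0,t]$.

For any path $g$ staying within $w$ of the axis during $[0,t]$,
$$|K(g\pm\psi)-K(g)|\le(48+72)\,w^2/t<\delta/4 .$$
Using each maximizer as a competitor in the other problem, we find $|V-V'|<\delta/4$ on the event above. On the same event, $\gamma_1\le w$ and $\gamma_1'\ge3w$ throughout $I=[t/3,t/3+T]$. This contradicts Proposition 6.2.

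Hence $\mathsf E\max_{r\le t}|\gamma(r)|\ge qw/2$. Apply (6.4). ∎

*Proof of Theorem 3.1.* We show that all four quantities are $\approx\sigma(t)$. The tail bound then follows from (4.1).

The upper bounds are (4.2) and $f\le\sigma$. The lower bound on $\ell(t)$ is Lemma 7.1, since $\eta$ is arbitrary.

For the remaining lower bounds, take $I=[0,T]$, $w^2=6t^\varepsilon\sigma(t)T$ and $x=6we_1$. Let
$$V=X((0,0),(t,0)),\qquad V'=X((0,x),(t,0)).$$
By Lemma 4.2, w.o.p. the two minimizers satisfy $\gamma_1\le w$ and $\gamma_1'\ge3w$ on $I$. Proposition 6.2 gives
$$\mathsf E|V-V'|\ge q\delta/4 .$$
Since $V$ and $V'$ both have the law of $X_t$, we obtain $\|A_t-\mathsf EA_t\|_1\ge q\delta/8$.

Next, choose the better of these two paths and connect its starting point optimally to $(-t,0)$. The choice is independent of the slab $[-t,0)$, so
$$0\ge\mathsf EX_{2t}\ge-2f(t)+\tfrac12\mathsf E|V-V'|-|x|^2/t .$$
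By (6.4), $|x|^2/t=o(q\delta)$. Therefore $f(t)\ge q\delta/20$ for large $t$.

Finally, $q\delta\ge\sigma(t)t^{-4\eta}$ by (6.4), and $\eta$ is arbitrary. ∎

## 8. The spatial structure of solutions

Let $V(x)$ be the maximum of $Y_0$ over paths on $[0,t]$ starting at $x$, and let $\gamma$ be the maximizer for $V(0)$. By time reversal, $(V(\cdot),\gamma)$ has the law of $(-U(t,\cdot)-\mu t,\ \Gamma_t(t-\cdot))$. In this section, overwhelming probability refers to the parameter $\tau$ and is uniform in $t\ge\tau$.

**Lemma 8.1.** *For every $\varepsilon>0$, w.o.p.,*
$$|\gamma(r)|^2\le\tau^\varepsilon\sigma(\tau)\max(r,1)\qquad\text{for all }r\le\tau.$$

*Proof.* Assume $\varepsilon<1/8$. Let $\tau_j=2^{-j}t$ for $0\le j\le J$, where $\tau\le\tau_J<2\tau$. Put $\Theta_j=\tau_j^\varepsilon\sigma(\tau_j)$ and $v_j=\gamma(\tau_j)/\tau_j$. The failure probabilities are summable over $j$, so w.o.p. Proposition 4.1 holds with $n=s=\tau_j$ for all $j$, and $\gamma$ lies in $B_t$.

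We have $Y_0(\gamma)\ge X_t\ge-\Theta_0$ and $Y_0(\gamma)+|v_0|^2t/2=Y_{v_0}(\gamma)\le\Theta_0$. Hence $|v_0|^2\le4\Theta_0/t$.

If $\gamma|_{[0,\tau_j]}$ lies in $B_{\tau_j}$, then Lemma 4.2 gives
$$|\gamma(r)-v_jr|^2\le6\Theta_j\max(r,1)\quad(r\le\tau_j),\qquad |v_{j+1}-v_j|^2\le12\Theta_j/\tau_j.\tag{8.1}$$
By Lemma 5.1,
$$\Theta_j/\tau_j\le C\tau^{2\varepsilon-1}\sigma(\tau)\,(\tau_j/\tau)^{2\varepsilon-1/2}.$$
The square roots of these bounds form a geometric series. So $|v_j|^2\le C\tau^{2\varepsilon-1}\sigma(\tau)$ as long as the containment has held at the earlier steps. Then (8.1) gives $|\gamma|\le C\tau_j^{1+\varepsilon}$ on $[0,\tau_j]$, which is the containment needed at the next step.

By induction, both bounds hold for $j=J$. Rename $\varepsilon$. ∎

*Proof of Theorem 3.2.* By Theorem 3.1, $|x|^2\approx\tau\sigma(\tau)$. By rotation invariance we may take $x=|x|e_1$.

For the upper bounds, let $Q=(\tau,\gamma(\tau))$. A competitor for $V(x)$ goes optimally from $(0,x)$ to $Q$ and then follows $\gamma$. By (2.2), Proposition 4.1 and Lemma 8.1, w.o.p.
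$$V(0)-V(x)\le X((0,0),Q)-X((0,x),Q)+\frac{|\gamma(\tau)-x|^2}{2\tau}\le C\tau^\varepsilon\sigma(\tau).$$
By symmetry, the same bound holds for $|V(0)-V(x)|$.

This argument uses only $|x|^2\le\tau^{1+\varepsilon}\sigma(\tau)$, so it also applies with any $\tau'\in[\tau,t]$ in place of $\tau$. Thus $|V(0)-V(x)|$ and $\max_{r\le\tau}|\gamma(r)|$ exceed $C\tau'^2$ with probability $O(\tau'^{-m})$ for every $m$. Levels above $Ct^2$ are controlled by Lemma 2.1. Both variables therefore have second moments $O(\tau^4)$, uniformly in $t$. The exceptional events contribute $o(1)$ to their means, and the two upper bounds follow.

The lower bound on the displacement is Lemma 7.1 at scale $\tau$. For the increments, apply Proposition 6.2 at scale $\tau$, with $I=[0,T]$, to $V(0)$ and $V(x)$. By Lemma 8.1, during $I$ the two maximizers stay w.o.p. within
$$\sqrt{\tau^\varepsilon\sigma(\tau)T}=o(|x|)$$
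of their starting points, because $T\le\tau^{1-\eta/2}$. Hence
$$\mathsf E|V(0)-V(x)|\ge q\delta/4\ge\sigma(\tau)\tau^{-4\eta}/4 .$$

For $\tau=t$, this also bounds the standard deviation of $U(t,0)$ from below. The matching upper bound holds because w.o.p. $X_t\le V(0)\le t^\varepsilon\sigma(t)$. ∎

## 9. Global minimizers

The absence of bi-infinite geodesics was proved for planar exponential last-passage percolation in [8] and recently announced for planar first-passage percolation in [19]. Alexander [2] proved it in all dimensions under hypotheses on curvature, concentration and the existence of a positive exponent. We use his idea that disjoint occurrence prevents geodesics from crowding. The final count is Newman's, as presented in [8].

*Proof of Theorem 3.4.* Write $\chi=\chi^+$. Lemma 5.1 gives $\chi\le1/2$. The first claim is trivial if $\chi=0$, so assume $\chi>0$.

**Parameters.** Fix a small $\kappa>0$ and let $\varepsilon=\kappa\chi/8$. Since $\sigma\approx f\approx\operatorname{sd}$, we have $\sigma(r)\le r^{\chi+\varepsilon/2}$ for large $r$, and $f(s)\ge s^{\chi-\varepsilon}$ along a sequence $s\to\infty$. For such $s$, put
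$$J=\lceil s^\kappa\rceil,\quad h=s/J,\quad s'=s-2h,\quad T=Js',\quad b=s^{\chi-\varepsilon}/8,\quad m=\lceil s^{3\varepsilon}\rceil .$$
Apply Proposition 4.1 with $n=2T$ and exponent $\varepsilon/4$. Its error is at most $\Theta=h^\chi s^\varepsilon$ for durations up to $h$. By Lemma 5.1, it is at most $\Theta'=\sqrt J\,s^{\chi+2\varepsilon}$ for durations up to $2T$. Note that
$$m\Theta=o(b),\qquad \Theta'=o(Jb).$$
Since $\mathsf EX_s^-\ge8b$ and $X_s\ge-s^{\chi+\varepsilon}$ w.o.p.,
$$\mathsf P\{X_s\le-4b\}\ge s^{-2\varepsilon}/3.\tag{9.1}$$

Let $\rho=\sqrt{h\Theta}$. A *class* consists of an interval $[a,a+s']\subset[-T,T]$ with $a\in s'\mathbb Z$, and two sites $y,y'\in\rho\mathbb Z^d$ of norm at most $T^2$. Its paths are those in $B_n$ on this interval whose ends are within $\sqrt d\rho$ of $y$ and $y'$. Put $v=(y'-y)/s'$, and divide the interval into *blocks* of length $h$.

A minimizer in the class is *good* if its excess is at least $-b$. In that case $Y_v\ge-2b$, by (2.2).

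**Few separated good minimizers.** For a given class, let $E$ be the event that there are a path in the class and a set $\mathcal J$ of at most $m$ blocks such that
$$\sum_{i\notin\mathcal J}Y_v(\gamma|_i)-\sum_{i\in\mathcal J}\frac{|D_i|^2}{2h}\ge-3b.\tag{9.2}$$
Here $D_i$ is the displacement in block $i$ minus $vh$. This event is increasing, and it is witnessed by the points collected outside $\mathcal J$.

On $E$, replace the path by an optimal one in each block of $\mathcal J$, and connect its ends to $(a-h,y-vh)$ and $(a+s'+h,y'+vh)$. By Proposition 4.1(a), the excess between these two fixed points is w.o.p. at least $-3b-Cm\Theta>-4b$. So (9.1) gives $\mathsf P(E)\le1-s^{-2\varepsilon}/4$. By the BK inequality, w.o.p. $E$ does not occur $m$ times disjointly in any class.

Call two paths *separated* if the points that both collect lie in at most one block. Suppose a class contains a list of $m$ pairwise separated good minimizers, with repetitions allowed. For each of them, let $\mathcal J$ be the set of blocks in which it shares a point with another member.

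By (2.2), the left side of (9.2) equals $Y_v(\gamma)$ minus the excesses of the blocks in $\mathcal J$. By Proposition 4.1(b), it is at least $-2b-m\Theta\ge-3b$. So $E$ would occur $m$ times disjointly. Hence, w.o.p., every such list has fewer than $m$ members.

**Gates.** In each class take a longest such list. Call the last point collected by a member of the list in any block a *gate*. A class has at most $mJ$ gates.

Any good minimizer in the class fails to be separated from some member, so they share two points of $\omega$ lying in different blocks. By uniqueness, the two paths coincide between these points. Thus every good minimizer passes through a gate of its class.

**Counting.** Let $\gamma$ be a minimizer on $[-T,T]$ with $\gamma(0)\in[0,T)^d$ and $\max|\gamma-\gamma(0)|\le RT$. Its excess on $[0,T]$ is at least $-\Theta'>-Jb$. By (2.3), one of its $J$ pieces of duration $s'$ is good. The same holds on $[-T,0]$. So $\gamma$ passes through a gate on each side of time 0, and these two gates determine $\gamma(0)$.

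There are $O((T/\rho)^{2d})$ ways to locate $\gamma(\pm T)$ on the grid $\rho\mathbb Z^d$. By Lemma 4.2, $\gamma$ stays within $\sqrt{12T\Theta'}\le\rho s^{O(\kappa)}$ of its chord. Each choice of endpoints therefore leaves only $s^{O(\kappa)}$ classes, and hence $s^{O(\kappa)}$ pairs of gates.

Since $\rho=T^{(1+\chi)/2+O(\kappa)}$, w.o.p. there are at most $T^{d-d\chi+O(\kappa)}$ possible values of $\gamma(0)$. Translation invariance gives $p_R(T)\le T^{-d\chi+O(\kappa)}$. Letting $\kappa\to0$ proves the first claim.

**Global minimizers grow at most linearly.** By the Borel–Cantelli lemma, a.s. Proposition 4.1 holds with $\varepsilon=1/10$ for all large dyadic $n$ and all dyadic $s\le n$.

Let $\gamma$ be a global minimizer. Put $r_j=2^j$ and $v_j=(\gamma(r_j)-\gamma(0))/r_j$. Let $n_j$ be the least dyadic number above $r_j+\max_{[0,r_j]}|\gamma|$. By Lemmas 4.2 and 5.1, on $[0,r_j]$ the path stays within $Cr_j^{4/5}n_j^{1/20}$ of its chord. For large $j$ it follows that
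$$n_j\le Cr_j(1+|v_j|),\qquad |v_j-v_{j-1}|\le Cr_j^{-3/20}(1+|v_j|).$$
So $(v_j)$ is bounded and $n_j=O(r_j)$. Negative times are treated in the same way.

Thus, for some integer $R$, we have $\max_{[-T,T]}|\gamma-\gamma(0)|\le RT$ for all $T\ge1$. If $\chi>0$, then $\inf_Tp_R(T)=0$. A countable union over $R$ and over unit cubes shows that a.s. there is no global minimizer.

**The case $d=1$.** This is a version of the argument of [18]. Let $w=t^\varepsilon\ell(t)$ and $\theta=(tw)^{-1/2}$. Raise the intensity to $1+\theta$ in the rectangle $[0,t]\times[-w,w]$. The new law has a density with second moment $e^2$, so $\mathsf EA_t$ changes by at most $e\operatorname{sd}(t)$.

Now raise the intensity to $1+\theta$ everywhere. With $a^3=1+\theta$, the map $(r,x)\mapsto(a^2r,ax)$ preserves the action and restores unit intensity. The optimal action is then distributed as $A_{a^2t}$. By Theorem 3.1, its minimizer stays in the rectangle w.o.p. Therefore
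$$e\operatorname{sd}(t)\ge\mathsf EA_t-\mathsf EA_{a^2t}-o(1)\ge c\,\theta t-C\sigma(t).$$
Since $\theta t=\sqrt{t/w}$ and $\ell(t)^2\approx t\sigma(t)$, we obtain $\sigma(t)^{5/4}\ge t^{1/4-O(\varepsilon)}$. Hence $\chi^-\ge1/5$. ∎

The inequalities of Rosenthal and Burkholder used above can be found in [20].

## References

1. K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results. *Ann. Probab.* 25 (1997).
2. K. S. Alexander, Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. arXiv:2001.08736.
3. A. Auffinger and M. Damron, A simplified proof of the relation between scaling exponents in first-passage percolation. *Ann. Probab.* 42 (2014).
4. A. Auffinger, M. Damron and J. Hanson, Rate of convergence of the mean for sub-additive ergodic sequences. *Adv. Math.* 285 (2015).
5. Y. Bakhtin, The Burgers equation with Poisson random forcing. *Ann. Probab.* 41 (2013).
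6. Y. Bakhtin, E. Cator and K. Khanin, Space-time stationary solutions for the Burgers equation. *J. Amer. Math. Soc.* 27 (2014).
7. Y. Bakhtin and K. Khanin, On global solutions of the random Hamilton–Jacobi equations and the KPZ problem. *Nonlinearity* 31 (2018).
8. R. Basu, C. Hoffman and A. Sly, Nonexistence of bigeodesics in integrable models of last passage percolation. arXiv:1811.04908.
9. R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations. arXiv:2312.14143.
10. J. van den Berg, A note on disjoint-occurrence inequalities for marked Poisson point processes. *J. Appl. Probab.* 33 (1996).
11. S. Chatterjee, The universal relation between scaling exponents in first-passage percolation. *Ann. of Math.* 177 (2013).
12. B. Dembin, D. Elboim, D. Hadas and R. Peled, Minimal surfaces in random environment. arXiv:2401.06768.
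13. W. E, K. Khanin, A. Mazel and Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing. *Ann. of Math.* 151 (2000).
14. C. D. Howard and C. M. Newman, Geodesics and spanning trees for Euclidean first-passage percolation. *Ann. Probab.* 29 (2001).
15. M. Kardar, G. Parisi and Y.-C. Zhang, Dynamic scaling of growing interfaces. *Phys. Rev. Lett.* 56 (1986).
16. C. Licea, C. M. Newman and M. S. T. Piza, Superdiffusivity in first-passage percolation. *Probab. Theory Related Fields* 106 (1996).
17. E. Medina, T. Hwa, M. Kardar and Y.-C. Zhang, Burgers equation with correlated noise. *Phys. Rev. A* 39 (1989).
18. C. M. Newman and M. S. T. Piza, Divergence of shape fluctuations in two dimensions. *Ann. Probab.* 23 (1995).
19. OpenAI, No bigeodesics in planar first-passage percolation. Preprint (2026).
20. D. L. Burkholder, Distribution function inequalities for martingales. *Ann. Probab.* 1 (1973).
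21. M. V. Wüthrich, Scaling identity for crossing Brownian motion in a Poissonian potential. *Probab. Theory Related Fields* 112 (1998).
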